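# The Automorphy of the Banana Manifold Partition Functions in Every Base Degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** The banana manifold is a Calabi–Yau threefold fibered in abelian surfaces over $\mathbb P^1$. Pietromonaco proved that its Gromov–Witten potentials in fiber classes are meromorphic Siegel modular forms of weight $2g-2$ for $g\ge2$. We extend this automorphy to all curve classes and all genera. For every $d\ge1$, the partition function of degree $d$ over $\mathbb P^1$ is
$$Z_d=\Psi_d\sum_{k\ge0}\lambda^{2k-2d}\,\mathcal K^d_{4d-4+2k}\big(\mathcal S_{d,k}/\chi_{10}^k\big).$$
Here $\Psi_d$ is an explicit series made from the fiber class potentials, $\mathcal K$ is an explicit series of differential operators, and $\mathcal S_{d,k}$ is a holomorphic Siegel–Jacobi form for $Sp_4(\mathbb Z)$ of weight $4d+12k$ and index $dE_8$. In particular, each potential of fixed genus and base degree converges and is determined by finitely many invariants.

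## 1 Introduction

Take a generic rational elliptic surface $S\to\mathbb P^1$ with zero section $s_0$ and fiber $f$. Its fiber square has twelve nodes, and blowing up the diagonal resolves them. The result
$$X=\mathrm{Bl}_\Delta(S\times_{\mathbb P^1}S)$$
is the *banana manifold*, a simply connected projective Calabi–Yau threefold with $b_2=20$ [Br]. It has an abelian surface fibration over $\mathbb P^1$ and two elliptic fibrations $p_1,p_2:X\to S$.

We have $H_2(S,\mathbb Z)=\mathbb Zs_0\oplus\mathbb Zf\oplus E_8(-1)$, and we write $(\,,)$ for the positive definite form on $E_8$. Let $\tilde\Delta\subset X$ be the preimage of the diagonal. A curve class $\gamma$, taken modulo torsion, has coordinates defined by
$$p_{1*}\gamma=ds_0+nf+\mu_1,\qquad p_{2*}\gamma=ds_0+mf+\mu_2,\qquad l=n+m-d-\tilde\Delta\cdot\gamma .$$
We call $d$ the *base degree*. Put $\mathbf e(t)=e^{2\pi it}$ and $(q,y,Q)=(\mathbf e(\tau),\mathbf e(z),\mathbf e(\sigma))$, where $\Omega=\left(\begin{smallmatrix}\tau&z\\z&\sigma\end{smallmatrix}\right)\in\mathfrak H_2$. For $w_1,w_2\in E_8\otimes\mathbb C$, the potentials and partition functions are
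$$F_{g,d}=\sum_{\gamma}\mathrm{GW}_{g,\gamma}\,Q^mq^ny^l\,\mathbf e\big((\mu_1,w_1)+(\mu_2,w_2)\big),\qquad \sum_{d\ge0}Z_d\mathsf v^d=\exp\sum_{d\ge1,\,g\ge0}\lambda^{2g-2}F_{g,d}\mathsf v^d .$$
The first sum is over nonzero classes of base degree $d$. We write $\lambda=2\pi x$.

The fiber class potentials $F_g=F_{g,0}$ were found by Pietromonaco [P1], from Bryan's Donaldson–Thomas computation [Br]:
$$F_g=12\sum_{(m,n,l)>0}c_{2g-2}(4nm-l^2)\,\mathrm{Li}_{3-2g}(Q^mq^ny^l).\tag{1.1}$$
Here $m,n\ge0$, and $l>0$ if $m=n=0$. The $c_{2g-2}$ are the Fourier coefficients of the index one weak Jacobi forms
$$\phi_{-2}=y-2+y^{-1}+O(q),\qquad\phi_0=\wp\,\phi_{-2},\qquad\phi_{2g-2}=\tfrac{|B_{2g}|}{2g(2g-2)!}E_{2g}\,\phi_{-2}\quad(g\ge2),$$
where $\wp=\frac1{12}+\frac y{(1-y)^2}+O(q)$. Up to a constant, $F_g$ is therefore a Maass lift, and for $g\ge2$ it is a meromorphic Siegel modular form of weight $2g-2$. The GW/DT correspondence assumed in [P1] is now a theorem of Pardon [Pa]. Fiber classes of some other banana manifolds are treated in [BP].

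Much less has appeared in positive base degree. Leigh [Le] computed unweighted Donaldson–Thomas invariants in some classes. Recently Pietromonaco [P2] computed $F_{0,1}$ and showed that every $F_{g,d}$ with $d\geq1$ is a combination of the theta series
$$\Theta_{d,\nu}=\sum_{(\mu_1,\mu_2)\equiv\nu}q^{\frac{(\mu_1,\mu_1)}{2d}}y^{\frac{(\mu_1,\mu_2)}d}Q^{\frac{(\mu_2,\mu_2)}{2d}}\mathbf e\big((\mu_1,w_1)+(\mu_2,w_2)\big),\qquad\nu\in(E_8/dE_8)^2 .$$
In particular $Z_d=\sum_\nu Z_{d,\nu}(\Omega,\lambda)\Theta_{d,\nu}$. He leaves open the modular behavior of the components. *Our goal is to determine this behavior for every genus and every base degree.*

Let $\square=q\partial_q\,Q\partial_Q-\frac14(y\partial_y)^2$. On a combination of the $\Theta_{d,\nu}$ we let it act through the components. With $(a)_r=a(a+1)\cdots(a+r-1)$, define
$$\mathcal K^d_k=\sum_{r\ge0}\frac{(-d\lambda^2\square)^r}{r!\,(k-\frac12)_r},\qquad\Psi_d=\exp\Big(\sum_{g\ge0}\lambda^{2g-2}(\mathcal K^d_{2g-2}-1)F_g+\tfrac{6d}5\,\mathcal K^d_0F_1\Big).$$
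By (1.1), $\Psi_d$ is an explicit power series in $\lambda^2$. Its constant term is $\Psi^d$, where $\Psi=\exp(\frac25\square F_0+\frac65F_1)$. Let $\chi_{10}$ be the Igusa cusp form.

**Theorem 1.1.** *For every $d\ge1$ there are unique holomorphic Siegel–Jacobi forms $\mathcal S_{d,k}$ for $Sp_4(\mathbb Z)$, of weight $4d+12k$ and index $dE_8$, such that*
$$Z_d=\Psi_d\sum_{k\ge0}\lambda^{2k-2d}\,\mathcal K^d_{4d-4+2k}\big(\mathcal S_{d,k}/\chi_{10}^k\big).$$

**Corollary 1.2.** *Let $d\ge1$.*

*(a) The quotients $Z_{d,\nu}/\Psi_d$ are Laurent series in $\lambda$ with coefficients meromorphic on $\mathfrak H_2$. Regard them as functions of the matrix $\Omega+\sqrt{-d}\,x\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, formal in $x$. Under the fractional linear action of $Sp_4(\mathbb Z)$ on this matrix, they transform with weight $6d-4$ in the Weil representation.*

*(b) Give $F_h$ weight $2h-2$ and $\square$ weight $2$. For every $g\ge0$, the series $F_{g,d}/\Psi^d$ is a polynomial of weight $2g-2+6d$ in the $\square^rF_h$ (with $r\ge1$, $h+r\ge2$) and the $\square^r(\mathcal S_{d',k}/\chi_{10}^k)$. Hence $F_{g,d}$ is determined by finitely many invariants, and it converges when $y$, $q/y$ and $Q/y$ are small.*

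We do not obtain a closed formula for all the $\mathcal S_{d,k}$, and we make no claim about convergence of the sum over the genus.

### 1.1 Outline of Topics

Section 2 collects facts about automorphic forms, and Section 3 describes the symmetries of the invariants. These symmetries supply the Siegel parabolic subgroup of $Sp_4(\mathbb Z)$. The missing generator comes from the elliptic fibration $p_2$, for which we need the modular transformation law predicted by Huang–Katz–Klemm [HKK] and Oberdieck–Pixton [OP]. The latter proved it for the Schoen threefold by a degeneration to products, which is not available for $X$.

We prove this law in Sections 4 and 5 by making $X$ a torus fixed locus in a family of Fano threefolds over $S$. The idea of using the polynomiality of such an auxiliary space is due to Chang–Guo–Li [CGL]. The localization formula is a relative version of those of Givental [G2] and Coates–Givental–Tseng [CGT], and the splitting of the quantum connection is in the spirit of Iritani [I]. Modularity then comes from monodromy, as in the physical arguments of [CKS, PS].

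In Section 6 we divide by $\Psi_d$ and obtain symmetric formal Fourier–Jacobi series. These converge by a theorem of Bruinier–Raum.

## 2 A Brief Review of Some Automorphic Forms

The vector $(\Theta_{d,\nu})_\nu$ has weight $4$ for the dual of the Weil representation $\rho_d$ of $Sp_4(\mathbb Z)$, which has finite image. A *holomorphic Siegel–Jacobi form* of weight $k$ and index $dE_8$ is a sum $\sum h_\nu\Theta_{d,\nu}$ in which $(h_\nu)$ is a holomorphic Siegel modular form of weight $k-4$ and type $\rho_d$ [Z]. These forms make up a finite dimensional space.

The copy of $SL_2(\mathbb Z)$ acting on $\tau$ acts in $\rho_d$ through the genus one Weil representation on the index $\nu_1$. The subgroup $GL_2(\mathbb Z)$ acts by $\nu\mapsto\nu U$. The law for integer translations of $\Omega$ says that $\sum h_\nu\Theta_{d,\nu}$ has integral exponents.

The following theorem extends a result of Aoki [A].

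**Theorem 2.1 (Bruinier–Raum [BR]).** *Let $\rho$ be a representation of $Sp_4(\mathbb Z)$ with finite image. Let $\sum_{m\ge0}h_m(\tau,z)Q^m$ be a formal series of holomorphic Jacobi forms of weight $k$, index $m$ and type $\rho$. If its Fourier coefficients have the $GL_2(\mathbb Z)$-symmetry of a Siegel modular form of weight $k$ and type $\rho$, then it is the expansion of such a form.*

For $A=\left(\begin{smallmatrix}a&b\\c&c'\end{smallmatrix}\right)\in SL_2(\mathbb Z)$ put $\mathsf j=c\tau+c'$. We say that a Laurent series $\phi(\tau,u,\lambda)$ in $\lambda$ has *weight $k$ and index $\mathsf M$* if for all $A$
$$\phi(A\tau,u/\mathsf j,\lambda/\mathsf j)=\mathsf j^k\,\mathbf e\big(c\,\mathsf M(u,x)/\mathsf j\big)\,\phi(\tau,u,\lambda).\tag{2.1}$$
Here $\mathsf M$ is a quadratic form. For example, $\exp(aE_2\lambda^2)$ has weight $0$ and index $-12ax^2$. The operator $\mathcal K^d_k$ is the Cohen–Kuznetsov lift, with the heat operator in place of the derivative.

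**Lemma 2.2.** *If a meromorphic function $\phi(\tau,z)$ has weight $k$ and index $mz^2$, then $Q^{-m}\mathcal K^d_k(\phi Q^m)$ has weight $k$ and index $m(z^2+dx^2)$. The same holds for vector-valued $\phi$.*

*Proof.* On the coefficient of $Q^m$, $\square$ acts as $\square_m=mq\partial_q-\frac14(y\partial_y)^2$. For the index $m$ slash action we have [EZ, §3]
$$(\square_m\phi)|_{k+2}A=\Big(\square_m+\big(k-\tfrac12\big)\frac{mc}{2\pi i\,\mathsf j}\Big)(\phi|_kA).$$
By induction,
$$\frac{(\square_m^r\phi)|_{k+2r}A}{r!\,(k-\frac12)_r}=\sum_{s=0}^r\frac1{(r-s)!}\Big(\frac{mc}{2\pi i\,\mathsf j}\Big)^{r-s}\frac{\square_m^s(\phi|_kA)}{s!\,(k-\frac12)_s}.$$
Multiplying by $(-d\lambda^2)^r$ and summing produces the factor $\mathbf e(c\,dmx^2/\mathsf j)$. ∎

## 3 Symmetries of the Gromov–Witten Invariants

The three banana curves $C_1,C_2,C_3$ have $(n,l,m)=(1,-1,0)$, $(0,-1,1)$, $(0,1,0)$ respectively. The sections of $S$ are $s_\mu=s_0+\frac12(\mu,\mu)f+\mu$, and they generate $H_2(S,\mathbb Z)$. For $d\ge1$ put $\mu=(\mu_1,\mu_2)$ and
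$$T=\begin{pmatrix}n&l/2\\l/2&m\end{pmatrix}-\frac1{2d}\big((\mu_i,\mu_j)\big)_{i,j}.$$
The section $(s_{\mu_1},s_{\mu_2})$ of $X$ has $d=1$ and $T=0$. The twenty functions $d,n,l,m,\mu_1,\mu_2$ are therefore independent on sections. So they are coordinates on $H_2(X,\mathbb Q)$, and sections span this space.

**Proposition 3.1.** *For $d\ge1$, the invariant $\mathrm{GW}_{g,\gamma}$ is unchanged by $(T,\mu)\mapsto(U^tTU,\ \mu U+d\nu)$ for $U\in GL_2(\mathbb Z)$ and $\nu\in E_8^2$. It vanishes unless $T$ is positive semidefinite.*

*Proof.* The fiberwise map $(x_1,x_2)\mapsto(x_1,x_2)U+(s_{\nu_1},s_{\nu_2})$ is an automorphism of the complement of the banana curves. This complement contains every section. So the induced action on $H_2(X)$ agrees with the stated linear map on sections, and hence everywhere.

A birational automorphism of $X$ over $\mathbb P^1$ is a composition of flops of fiber curves between smooth projective threefolds [Ko]. A flop preserves the invariants of all genera in classes not spanned by the flopped curves [LR]. This proves the invariance; the case $U=1$ is [P2, Theorem C].

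The conditions $d,m\ge0$ and $(\mu_2,\mu_2)\le2dm$ define a convex cone in $H_2(S,\mathbb R)$. It contains $f$. It contains every other irreducible curve $\beta$, since $2dm-(\mu_2,\mu_2)=\beta^2+d^2$ and $\beta^2\ge-1$. Thus $T_{22}\ge0$ on effective classes, and the invariance gives the last claim. ∎

From now on $p=p_2$, and classes on $S$ are identified with their pullbacks. Let $\Lambda=\mathbb Z\oplus E_8$. We regard $u=(z,w_1)\in\Lambda_{\mathbb C}$ as the class in $H^2(X)$ with $u\cdot\gamma=lz+(\mu_1,w_1)$. Then
$$\mathfrak n:=\ker\big(p_*:H^2(X)\to H^0(S)\big)=\Lambda_{\mathbb C}\oplus H^2(S).$$
For $\beta=ds_0+mf+\mu_2$ we have
$$\mathsf m_\beta(u):=-\tfrac12\,\beta\cdot p_*(u^2)=mz^2+z(\mu_2,w_1)+\tfrac d2(w_1,w_1).\tag{3.1}$$
By linearity it suffices to check this for $\beta=s_\mu$. There $p_1$ identifies $p^{-1}(s_\mu)$ with $S$, and $u$ restricts to the functional $(\mu_1,w_1+z\mu)$, which gives (3.1).

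The partition functions of the elliptic fibration are defined by
$$\sum_\beta\mathsf Z_\beta(\tau,u,\lambda)\,\mathsf Q^\beta=\exp\sum_{g,\ p_*\gamma\ne0}\mathrm{GW}_{g,\gamma}\,\lambda^{2g-2}q^n\,\mathbf e(u\cdot\gamma)\,\mathsf Q^{p_*\gamma}.$$
As formal series they satisfy the elliptic law
$$\mathsf Z_\beta(\tau,u+\nu\tau,\lambda)=\mathbf e\big(-\mathsf m_\beta(\nu)\tau-\mathsf m_\beta(\nu,u)\big)\,\mathsf Z_\beta(\tau,u,\lambda),\qquad\nu\in\Lambda,\tag{3.2}$$
where $\mathsf m_\beta(\nu,u)=\mathsf m_\beta(\nu+u)-\mathsf m_\beta(\nu)-\mathsf m_\beta(u)$. It is enough to check this on the logarithm. For $d\ge1$ it is Proposition 3.1. For $\beta=mf$ it holds because, by (1.1), the coefficient of $Q^m$ in $F_g$ is the weak Jacobi form $12\phi_{2g-2}|V_m$.

We need one more evaluation. A section $s_\mu$ has normal bundle $\mathcal O(-1)$, so the genus zero invariants of $X$ over it are those of $p^{-1}(s_\mu)\cong S$. By Bryan–Leung [BL], the genus zero invariants of $S$ in the classes $s_{\mu'}+kf$ have generating series $\prod_{n\geq1}(1-q^n)^{-12}$. Hence
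$$\mathsf Z_{s_\mu}=\lambda^{-2}\,\frac{\theta_{E_8}(\tau,w_1+z\mu)}{\prod_{n\ge1}(1-q^n)^{12}}+O(\lambda^0),\tag{3.3}$$
where $\theta_{E_8}$ is the usual theta function of weight $4$.

The next two sections prove the following result.

**Theorem 3.2.** *For every $\beta$, the coefficients of $\mathsf Z_\beta$ in $\lambda$ are holomorphic on $\mathfrak H\times\Lambda_{\mathbb C}$. The series $\prod(1-q^n)^{12d}\,\mathsf Z_\beta$ has weight $6d$ and index*
$$\mathsf M_\beta=\mathsf m_\beta(u)+\tfrac12\,\beta\cdot(\beta+K_S)\,x^2.$$

## 4 Localization on an Auxiliary Fivefold

In this section we place $X$ inside a variety whose invariants are Laurent polynomials, and compare the two theories. A curve is *vertical* if it is contracted by the map to $S$. Degrees of cohomology classes are complex degrees, and odd classes obey the usual sign rule.

### 4.1 The Fivefold and its Correlators

Let $H$ be the divisor class with $H\cdot\gamma=3n+l$. The fibers of $p$ are irreducible nodal or smooth curves of genus one, except for twelve cycles $C_1\cup C_3$. Since $H\cdot C_1=2$ and $H\cdot C_3=1$, the class $H$ embeds $X$ as a family of plane cubics $\{G=0\}$ in a bundle $\mathbb P(V)\to S$. Its class is $3H+\ell$ with $\ell\in H^2(S)$. Let $\omega_1,\omega_2,\omega_3$ be the Chern roots of $V$.

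View $\mathbb P(V)$ as the hyperplane $\{x_0=0\}$ in $\mathbb P(V\oplus\mathcal O)$, and define
$$M=\mathrm{Bl}_X\,\mathbb P(V\oplus\mathcal O)=\{\mathsf aG=\mathsf bx_0\}\subset P .$$
Here $P$ is a $\mathbb P^1$-bundle over $\mathbb P(V\oplus\mathcal O)$ with coordinates $(\mathsf a:\mathsf b)$. Let $\mathbb C^*$ scale $x_0$ and $\mathsf b$ with opposite weights, and set the equivariant parameter to $1$. The divisors of $x_0,\mathsf a,\mathsf b$ have classes $H+1$, $D$, $2H+D+\ell-1$, and $M$ has class $3H+D+\ell$.

The fixed locus is
$$Y=X\sqcup\mathbb P(V)\sqcup S,\qquad X=M\cap\{x_0=\mathsf b=0\}.$$
The weights of $(H,D)$ on the three components are $(0,0)$, $(0,1)$ and $(-1,0)$. On $X$ we have $D=0$, and the normal bundle $\mathcal N$ has Chern roots $H+1$ and $2H+\ell-1$.

We identify the specialized equivariant cohomology of $M$ with $\mathcal H=H^*(Y)$. It has the pairing $(a,b)=\int_Yab/e(\mathcal N)$, with dual bivector $\eta^{-1}$. Let $\Pi_X$ be the projection onto $H^*(X)$.

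Call $(g,N,\beta)$ *stable* if $\beta\ne0$ is effective, or if $\beta=0$ and $2g-2+N>0$. In that case let $\bar\psi_i$ be the pullback of $\psi_i$ from $\overline{\mathcal M}_{g,N}(S,\beta)$. These classes are nilpotent. With $t^\gamma=t_1^{H\cdot\gamma}t_2^{(2H+D)\cdot\gamma}$, define multilinear forms on $\mathcal H[[\zeta]]$ by
$$\mathcal C^M_{g,N,\beta}(a_1\zeta^{k_1},\dots,a_N\zeta^{k_N})=\sum_{\gamma\mapsto\beta}t^\gamma\int_{[\overline{\mathcal M}_{g,N}(M,\gamma)]^{\rm vir}}\prod_i\mathrm{ev}_i^*(a_i)\,\bar\psi_i^{k_i}.$$
The form $\mathcal C^M_{0,3,0}$ defines the vertical quantum product $\star$.

**Lemma 4.1.** *These correlators are Laurent polynomials in $t_1,t_2$, and polynomials if $\beta=0$.*

*Proof.* The classes $H$ and $2H+D$ are relatively globally generated. So their degrees on effective classes over $\beta$ are bounded below, by zero if $\beta=0$. Their sum is relatively ample and equals $c_1(M)$ modulo $H^2(S)$. Since $M$ is compact, an equivariant integral vanishes once the virtual dimension exceeds the degree of the integrand. ∎

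Call an even operator $R\in\mathrm{End}(\mathcal H)[[\zeta]]$ *symplectic* if $R^*(-\zeta)R(\zeta)=1$. Given a system of correlators $\mathcal C$, let $\mathcal C|R$ be the usual sum over connected graphs with stable vertices. We place $\mathcal C$ at the vertices, $R$ on the legs, and on the edges
$$B_R=\frac{\eta^{-1}-\big(R(\zeta)\otimes R(\zeta')\big)\eta^{-1}}{\zeta+\zeta'}.$$
Each such sum is finite. On the exponential generating function, the operation is $\exp(\frac{\lambda^2}2\partial_{B_R})$ followed by the substitution $R$. Since $B_{RR'}=B_R+(R\otimes R)B_{R'}$, we have $(\mathcal C|R)|R'=\mathcal C|RR'$.

### 4.2 The Localization Formula

Let $\langle\cdots\rangle$ denote the genus zero invariants of $M$, summed with weight $t^\gamma$ over vertical $\gamma\ne0$. Define $J$ by
$$(J(\zeta),b)=(1,b)+\Big\langle\frac b{\zeta(\zeta-\psi)}\Big\rangle .$$
Its coefficients are rational in $\zeta$. We expand such functions at $\zeta=0$, and write $[\ ]_+$ for the part with nonnegative powers. Put
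$$\epsilon(\zeta)=\zeta+[-\zeta J(-\zeta)]_+ .$$
Define $\mathcal C^Y$ in the same way as $\mathcal C^M$, using maps to $Y$ and twisting by the inverse Euler class of the index of $\mathcal N$. We also sum over $r\ge0$ further markings carrying $\epsilon(\psi)$, with a factor $1/r!$. These markings are forgotten in the definition of $\bar\psi_i$.

**Proposition 4.2.** *There is a symplectic $H^*(S)$-linear operator $R=1+O(t_1,t_2)$ with $\mathcal C^M=\mathcal C^Y|R$. The projector $\Pi=R^{-1}\Pi_XR$ satisfies*
$$\zeta t_1\partial_{t_1}\Pi=[H\star,\Pi],\qquad\zeta t_2\partial_{t_2}\Pi=[(2H+D)\star,\Pi].\tag{4.1}$$

*Proof.* We use virtual localization [GP]. A finite cover of $\mathbb C^*$ acts on the domain of a fixed map. Each component is either fixed pointwise and mapped to $Y$, or else is *moving*. A moving component is a vertical rational curve with at most two special points. A *vertex* is a connected component of the union of the pointwise fixed components.

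A node between a vertex and a moving component has a smoothing parameter of nonzero weight, so it persists in the fixed locus. The localization contribution factors when we cut at such nodes. A vertex contributes a twisted integral on $Y$, and the two branches of a node are joined by $\eta^{-1}/(-\psi-\psi')$.

We underline an insertion to keep only the fixed loci where that marking lies on a moving component. Its $\psi$ class then has nonzero weight, so the expressions
$$(\epsilon(\zeta),b)=\Big\langle\underline{\tfrac b{-\zeta-\psi}}\Big\rangle,\qquad(\mathsf A(\zeta)a,b)=(a,b)+\Big\langle a,\underline{\tfrac b{-\zeta-\psi}}\Big\rangle,\qquad(\mathsf B,a\otimes b)=\Big\langle\underline{\tfrac a{-\zeta-\psi}},\underline{\tfrac b{-\zeta'-\psi}}\Big\rangle$$
are power series. The last two formulas define $\mathsf A$ and $\mathsf B$. The first holds because a marking on a vertex contributes only negative powers of $\zeta$.

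*Genus zero.* Define
$$(a,\mathsf L(\zeta)b)=(a,b)+\Big\langle a,\frac b{\zeta-\psi}\Big\rangle,\qquad\mathsf V(a,b)=\frac{(a,b)}{\zeta+\zeta'}+\Big\langle\frac a{\zeta-\psi},\frac b{\zeta'-\psi}\Big\rangle .$$
Let $\langle\!\langle\cdots\rangle\!\rangle$ be the vertical genus zero twisted invariants of $Y$ with the further $\epsilon$-markings, including degree zero terms when they are stable. Define $\mathsf L_Y$ and $\mathsf V_Y$ by the same formulas with double brackets.

In genus zero, $\psi_1+\psi_2$ is the boundary divisor separating the two markings. In both theories this gives
$$\mathsf V(a,b)=\frac{(\mathsf L(\zeta)a,\mathsf L(\zeta')b)}{\zeta+\zeta'},\qquad\mathsf L^*(-\zeta)\mathsf L(\zeta)=1.\tag{4.2}$$
For a power series $\mathbf a(\zeta)$, taking a residue in $\zeta'$ in (4.2) for $Y$ yields
$$\mathsf K_\zeta(b,\mathbf a):=(b,\mathbf a(-\zeta))+\Big\langle\!\!\Big\langle\frac b{\zeta-\psi},\mathbf a(\psi)\Big\rangle\!\!\Big\rangle=\big(\mathsf L_Y(\zeta)b,\ [\mathsf L_Y\mathbf a]_+(-\zeta)\big).$$
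Now localize $\mathsf L$ and $\mathsf V$. Each descendant marking lies either on a moving component or on a vertex, and these cases give the two terms of $\mathsf K$. We find
$$(a,\mathsf L(\zeta)b)=\mathsf K_\zeta(b,\mathsf Aa),\qquad\mathsf V(a,b)=\mathsf V_Y(a,b)+\big(\mathsf K_\zeta(a,\cdot)\otimes\mathsf K_{\zeta'}(b,\cdot)\big)(\mathsf B).$$
Set $R=[\mathsf L_Y\mathsf A]_+$. The first identity reads $\mathsf L=R^*(-\zeta)\mathsf L_Y$. By (4.2), $R$ is symplectic and $R=\mathsf L_Y\mathsf L^{-1}$. The second identity then reads $[(\mathsf L_Y\otimes\mathsf L_Y)\mathsf B]_+=B_R$.

Both $\mathsf L$ and $\mathsf L_Y$ are $H^*(S)$-linear, because the curves are vertical. Since $\mathsf L_Y$ commutes with $\Pi_X$, we have $\Pi=\mathsf L\Pi_X\mathsf L^{-1}$. Thus (4.1) follows from the quantum differential equation $\zeta t_1\partial_{t_1}\mathsf L=H\star\mathsf L-\mathsf LH$ and its analog for $t_2$.

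*The general case.* Call a vertex *essential* if it is not entirely contracted when the induced map to $S$ is stabilized. Each connected piece of the rest of the curve is a vertical genus zero curve. It is attached at one node and unmarked, or attached at one node with one marking, or attached at two nodes and unmarked. So $\mathcal C^M$ is a sum over stable graphs of twisted integrals on $Y$, with descendant insertions $\epsilon$, $\mathsf A$ and $\mathsf B$ from the three kinds of piece. Each $\bar\psi_i$ restricts to the corresponding $\bar\psi$ class of an essential vertex.

At a leg or half-edge of a vertex, $\psi-\bar\psi$ is the divisor where this marking lies on a vertical genus zero tail whose other markings all carry $\epsilon$. As in [KM], using this repeatedly replaces an insertion $\mathbf a(\psi)\bar\psi^k$ by $[\mathsf L_Y\mathbf a]_+(\bar\psi)\bar\psi^k$. This turns $\mathsf A$ into $R$ and $\mathsf B$ into $B_R$. ∎

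### 4.3 The Mirror Map

Put $[a]_k=\prod_{j\le k}(a+j\zeta)/\prod_{j\le0}(a+j\zeta)$ and
$$I=\sum_{k,k'\ge0}t_1^kt_2^{k'}\,\frac{[3H+D+\ell]_{k+k'}}{[H+1]_k\,[2H+D+\ell-1]_{k'}\,[D]_{k'-2k}\,\prod_i[H+\omega_i]_k}.$$
As $\zeta\to\infty$ we have $I=1+t_2/\zeta+O(\zeta^{-2})$. The fiber of $P\to S$ is toric. Givental's equivariant mirror theorem [G1] identifies $e^{-t_2/\zeta}I$ with its $J$-function twisted by the Euler class of the ample bundle $3H+D+\ell$. The same identity holds over $S$, since the spaces of vertical maps to $P$ are associated bundles. The twisted $J$-function restricts to that of the zero locus [Co, Proposition 2.1]; this uses convexity only on the curves being counted. Therefore
$$J=e^{-t_2/\zeta}I.\tag{4.3}$$

We will specialize to $t_1=t/27$ and $t_2=t$, and use the coordinate
$$\xi=t/(1+t)\qquad\text{on}\qquad\mathcal U=\{\xi\in\mathbb C:\xi^3\ne1\}.$$
Call a Laurent series in $t$ *regular* if it converges in a punctured disc and continues holomorphically along every path in $\mathcal U\setminus\{0\}$.

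We recall the classical theory of the cubic theta functions [BB, BBG]:
$$\vartheta_a(\mathsf q)=\sum_{i,j\in\mathbb Z}\mathsf q^{i^2+ij+j^2},\qquad\vartheta_c(\mathsf q)=3\mathsf q^{1/3}\prod_{i\ge1}\frac{(1-\mathsf q^{3i})^3}{1-\mathsf q^i}.$$
The mirror map $\mathsf q=\xi^3/27+\cdots$ of ${}_2F_1(\frac13,\frac23;1;\xi^3)$ is inverted by $\xi=\vartheta_c(\mathsf q)/\vartheta_a(\mathsf q)$, and this hypergeometric function equals $\vartheta_a(\mathsf q)$.

We set $\mathsf q=q^{1/3}=\mathbf e(\tau/3)$. Then $\vartheta_a(\mathsf q)$ has weight one and $\xi$ is a Hauptmodul for
$$\Gamma'=\{A\in SL_2(\mathbb Z):a\equiv1\ (3),\ b\equiv0\ (9)\},$$
which is $\Gamma(3)$ in the variable $\tau/3$. The set $\mathfrak H'=\{\tau:\vartheta_a(q^{1/3})\ne0\}$ is a covering space of $\mathcal U\setminus\{0\}$ with group $\Gamma'$. Since $\vartheta_a(q^{1/3})=\vartheta_a(q)+2\vartheta_c(q)$ and $\vartheta_c$ has no zeros,
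$$\mathfrak H'\cup(\mathfrak H'-1)=\mathfrak H.\tag{4.4}$$
Put $\varpi=(1-\xi)\,\vartheta_a(q^{1/3})$.

Let $\mathcal C^X$ be the ordinary, untwisted correlators of $X$, defined with the classes $\bar\psi_i$, the Poincaré pairing and the weights $q^{H\cdot\gamma/3}$. These weights amount to setting $u$ equal to
$$u_0=(\tau/3,0).$$
We give $\zeta$ degree one.

**Lemma 4.3.** *Let $a_1,\dots,a_N\in H^*(X)[\zeta]$ be homogeneous, with $N\ge1$. Then $\mathcal C^Y_{g,N,\beta}(a_1,\dots,a_N)$ vanishes if $\sum\deg a_i>N$. If $\sum\deg a_i=N$, it equals*
$$(-1)^{1-g}\,\varpi^{2-2g-N}\,\kappa^\beta\ \mathcal C^X_{g,N,\beta}(a_1,\dots,a_N),$$
*where $\beta\mapsto\kappa^\beta$ is a character of $H_2(S,\mathbb Z)$ with regular values.*

*Proof.* By the string equation, $\mathcal C^Y$ is unchanged when $\epsilon-\zeta$ is replaced by $[e^{-t_2/\zeta}(\epsilon-\zeta)]_+$. By (4.3) we may therefore take $\epsilon=\zeta+[-\zeta I(-\zeta)]_+$.

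On $X$ only the terms of $I$ with $k'\ge2k$ survive. The product $[H+1]_k[2H+\ell-1]_{k'}$ is $(-1)^{k'}$ plus terms of positive degree. The remaining factors have total degree zero. Summing over $k'$ by the binomial theorem, the degree zero part of $I|_X$ is
$$(1-\xi)^{1+(3H+\ell)/\zeta}\sum_{k\ge0}\Big(\frac{\xi^3}{27}\Big)^k\frac{[3H+\ell]_k}{\prod_i[H+\omega_i]_k}=\varpi\Big(1+\frac\delta\zeta+O(\zeta^{-2})\Big).$$
Write $\delta=\delta_HH+\delta_S$ with $\delta_S\in H^2(S)$. Then $t_1t_2^2e^{\delta_H}$ is the mirror map $q^{1/3}$. The components of $\delta_S$ are combinations of $\log(1-\xi)$ and of parameter derivatives of a hypergeometric series in $\xi^3$ divided by $\vartheta_a$. They are therefore regular.

Thus $\epsilon=(1-\varpi)\zeta+\varpi\delta$ on $X$, up to terms of degree at least two. The twisting class is $(-1)^{1-g+\ell\cdot\beta}$ up to positive degree. The virtual dimension for $X$ is the number of markings. This gives the vanishing, and shows that only the leading terms matter when $\sum\deg a_i=N$. The dilaton and divisor equations sum the further markings to $\varpi^{2-2g-N}e^{\delta\cdot\gamma}$. The formula follows with $\kappa^\beta=(-1)^{\ell\cdot\beta}e^{\delta_S\cdot\beta}$. ∎

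### 4.4 Frames and their Monodromy

We do not know the analytic behavior of $R$. We will replace it by an operator that we can continue, using only the projector $\Pi$.

**Lemma 4.4.** *The coefficients of $\Pi$ in $\zeta$ are rational functions of $t_1,t_2$. They have no poles where $1+t_2\ne0$ and $27t_1t_2^2\ne(1+t_2)^3$, and in particular none on $\mathcal U$. The operator $H\star$ is nilpotent on the image of $\Pi|_{\zeta=0}$.*

*Proof.* Put $\hat H=H+\zeta t_1\partial_{t_1}$, $\hat D=D+\zeta(t_2\partial_{t_2}-2t_1\partial_{t_1})$ and $\hat G=3\hat H+\hat D+\ell+\zeta$. Then
$$\hat D(2\hat H+\hat D+\ell-1)I=t_2\hat GI,\qquad(\hat H+1)\prod_i(\hat H+\omega_i)\,I=t_1\hat D(\hat D-\zeta)\hat GI .$$
We have $I=e^{t_2/\zeta}\mathsf L^*1$. So these equations at $\zeta=0$ give relations between the commuting operators $H\star$ and $D\star+t_2$. Classes of positive degree on $S$ act nilpotently. Hence every joint eigenvalue $(\mathsf h,\mathsf d)$ satisfies
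$$\mathsf d(2\mathsf h+\mathsf d-1)=t_2(3\mathsf h+\mathsf d),\qquad\mathsf h^3(\mathsf h+1)=t_1\mathsf d^2(3\mathsf h+\mathsf d).$$
Near $(0,0)$ the first equation gives $\mathsf d=-3t_2\mathsf h/(1+t_2)+O(\mathsf h^2)$. The second becomes
$$\mathsf h^3\Big(1-\frac{27t_1t_2^2}{(1+t_2)^3}+O(\mathsf h)\Big)=0 .$$
In the stated region, the eigenvalue $(0,0)$ is therefore isolated from the others, locally uniformly in $(t_1,t_2)$.

Fix a point of the region. Choose a linear combination $\mathsf C$ of the two operators which is nonzero at every other joint eigenvalue there. Near this point, the projector onto the generalized $(0,0)$-eigenspace is the Riesz projector of $\mathsf C$ at $0$. So it is holomorphic on the region. It is also rational, being the projector onto the generalized kernel of a polynomial matrix.

At the origin it equals $\Pi_X$. By (4.1) it commutes with $\Pi^{(0)}$, where $\Pi=\sum\Pi^{(j)}\zeta^j$. Commuting idempotent power series with the same constant term are equal, so it is $\Pi^{(0)}$.

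For $j\ge1$, the identity $\Pi^2=\Pi$ expresses the diagonal blocks of $\Pi^{(j)}$, relative to $\Pi^{(0)}$, through earlier coefficients. Equation (4.1) expresses $[\mathsf C,\Pi^{(j)}]$ as a derivative of $\Pi^{(j-1)}$. At our point, $\mathrm{ad}\,\mathsf C$ is invertible on the off-diagonal blocks. The lemma follows by induction on $j$. ∎

Following Kato [Ka, II §4.2], define $W$ on $\mathcal U$ by
$$\partial_\xi W=[\partial_\xi\Pi,\Pi]\,W,\qquad W|_{\xi=0}=1 .$$
This is solved order by order in $\zeta$, and the solution continues along every path in $\mathcal U$. A *frame* is a germ at $\xi=0$ obtained by continuing this solution around a loop. The projector $\Pi$ is even and $H^*(S)$-linear, and $\Pi^*(-\zeta)=\Pi(\zeta)$. So every frame is symplectic and $H^*(S)$-linear, has regular entries, and satisfies $\Pi W=W\Pi_X$.

It follows that $RW$ commutes with $\Pi_X$. Let $h$ be its restriction to $H^*(X)[[\zeta]]$. For $N\ge1$ and arguments in $H^*(X)[[\zeta]]$, Proposition 4.2 gives
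$$\mathcal C^M|W=\mathcal C^Y|h.\tag{4.5}$$

**Lemma 4.5.** *For every frame, $h|_{\zeta=0}$ preserves $H^6(X)$.*

*Proof.* Set $\zeta=0$. Let $[E]\in H^4(X)$ be the pullback of the point class of $S$. The plane $\mathcal P=[E]\cdot H^*(X)$ is spanned by $[E]$ and $[\mathrm{pt}]$. It carries the nondegenerate form $([E]a,[E]b)\mapsto([E]a,b)$, and $H^6(X)$ is one of its two isotropic lines.

The operator $W^{-1}(H\star)W$ is self-adjoint and nilpotent on $\mathcal P$. Where it is nonzero, its kernel is therefore isotropic. For the initial frame at $t=0$ this kernel is $H^6(X)$. So the operator kills $[\mathrm{pt}]$ near $t=0$, and hence on every branch.

For any frame we thus have $H\cup W[\mathrm{pt}]=0$ at $t=0$, which forces $W[\mathrm{pt}]\in H^6(X)$ there. Finally, $h$ is an isometry of $\mathcal P$ over $\mathbb C[[t]]$ that equals $W$ at $t=0$. It permutes the two isotropic lines, so it fixes $H^6(X)$. ∎

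## 5 The Modularity of the Elliptic Fibration

We now prove Theorem 3.2. The point is that $H^*(S)$-linearity leaves very little freedom for $h$. What remains can be read off from the known series (3.3).

**Lemma 5.1.** *The operator $h$ does not lower degree. Its degree preserving part is*
$$\bar h=(1+\alpha_0\,\zeta\,p^*p_*)\,h_0,$$
*where $\alpha_0\in\mathbb C[[t]]$ and $h_0$ is a graded $H^*(S)$-linear isometry of the Poincaré pairing. The map $h_0$ preserves $\mathfrak n$ and $H^2(S)$, and induces $\pm1$ on $\mathfrak n/H^2(S)=\Lambda_{\mathbb C}$.*

*Proof.* We first claim that $H^4(X)=H^2(S)\cdot H^2(X)$. A class $a\in H^2(X)$ orthogonal to the right side satisfies $p_*(aa')=0$ for all $a'\in H^2(X)$. Taking $a'\in H^2(S)$ gives $a\in\mathfrak n$. Taking $a'\in\Lambda$ gives $a\in H^2(S)$, by (3.1). Taking $a'=H$ gives $a=0$. Thus $1$, $\mathfrak n$ and $H$ generate the even cohomology over $H^*(S)$.

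The annihilator of $[E]$ in the even cohomology is $\mathfrak n\oplus H^4\oplus H^6$, and $h$ preserves it. So $h$ does not lower the degree of $\mathfrak n$. By Lemma 4.5 applied to $[E]H$, the class $h(H)|_{\zeta=0}$ has no component in $H^0$. The only odd cohomology is $H^3$. Hence $h$ never lowers degree.

The leading part of the pairing on $H^*(X)$ is minus the Poincaré pairing. So $h_0=\bar h|_{\zeta=0}$ is an isometry of the latter, and $p_*h_0(H)$ is a unit. Choose $\alpha_0$ so that the stated formula holds on $H$. It holds on $1$, $\mathfrak n$ and $H^3$ as well, and therefore everywhere.

The induced map on $\Lambda_{\mathbb C}$ preserves every $\mathsf m_\beta$. By (3.1) it preserves $z^2$ and every $z(\mu,w_1)$, so it is $\pm1$. ∎

Fix an ample class $b_0$ on $S$. For a frame $W$ and $\beta\ne0$ effective, define
$$\mathcal F^W_{g,\beta}(u)=\frac{(-1)^{1-g}}{b_0\cdot\beta}\sum_{N\ge0}\frac{(2\pi i)^N}{N!}\,(\mathcal C^M|W)_{g,N+1,\beta}\big(b_0\,\Pi_XW^{-1}1,\ u,\dots,u\big),$$
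and put $\sum\mathsf Z^W_\beta\mathsf Q^\beta=\exp\sum\lambda^{2g-2}\mathcal F^W_{g,\beta}\mathsf Q^\beta$. By Lemma 4.1, the coefficients of $\mathsf Z^W_\beta$ in $u$ and $\lambda$ are regular. A loop that carries $W$ to $W'$ carries $\mathsf Z^W_\beta$ to $\mathsf Z^{W'}_\beta$.

**Proposition 5.2.** *For each frame there are a sign, a series $\alpha\in\mathbb C[[t]]$ and a linear map $\varphi:\Lambda_{\mathbb C}\to H^2(S)[[t]]$ such that for all $\beta$*
$$\mathsf Z^W_\beta(u,\lambda)=\kappa^\beta\exp\big(\alpha\,\mathsf M_\beta(u,x)+\beta\cdot\varphi(u)\big)\,\mathsf Z_\beta\big(\tau,\ u_0\pm u/\varpi,\ \lambda/\varpi\big).\tag{5.1}$$

*Proof.* We evaluate the right side of (4.5). Each leg has degree at least one. Each edge $B_h$ has degree at least two, and its leading part is minus the bivector $B_{\bar h}$ of the Poincaré pairing. By Lemma 4.3, only the leading parts contribute. The vertex factors and edge signs multiply to $(-1)^{1-g}\varpi^{2-2g-(N+1)}\kappa^\beta$, and what remains is $\mathcal C^X|\bar h$.

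The first leg is $b_0\,\Pi_XR1$. From $\mathcal C^M_{0,3,0}(1,a,b)=(a,b)$ we get $\mathcal C^Y_{0,3,0}(R1,a,b)=(a,b)$. Take $a=1_X$ and $b=[\mathrm{pt}]$. Lemma 4.3 then shows that the leading part of this leg is $\varpi b_0$.

It remains to compute $\mathcal C^X|(1+\alpha_0\zeta p^*p_*)$ on arguments in $\mathfrak n$. The legs are unchanged. The edge is $-\alpha_0$ times the pullback of the diagonal of $S$:
$$-\alpha_0\Big(1\otimes[E]+[E]\otimes1+\sum_ib_i\otimes b^i\Big),$$
where $b_i,b^i$ are dual bases of $H^2(S)$. A vertex that receives the class $1$ contributes zero, by the string equation and $[E]\cdot\mathfrak n=0$. The graph sum is thus the action of $\exp(-\frac12\alpha_0\lambda^2\sum\partial_{b_i}\partial_{b^i})$ on the exponential generating function of $\mathcal C^X$.

Evaluate that function at $v+b$, with $v\in\Lambda_{\mathbb C}$ and $b\in H^2(S)$. For $\beta=0$, only constant maps of genus zero and one involve $b$. Their contributions involving $b$ are $b\cdot p_*(v^2)/2\lambda^2$ and $-c_2(X)\cdot b/24$. The surface over a general very ample curve $b$ has Euler number $12f\cdot b$, so $c_2(X)\cdot b=-12K_S\cdot b$. Up to a factor independent of $b$ and $\mathsf Q$, the generating function is therefore
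$$\sum_\beta\mathsf Z_\beta\Big(\tau,u_0+\frac v{2\pi i},\lambda\Big)\,\mathsf Q^\beta\exp\Big(b\cdot\Big(\beta+\frac{K_S}2+\frac{p_*(v^2)}{2\lambda^2}\Big)\Big).$$
Each term is an eigenfunction of our operator. Relative to the term $\beta=0$, the eigenvalue is
$$\exp\Big(-\frac{\alpha_0}2\big(\lambda^2\beta\cdot(\beta+K_S)+\beta\cdot p_*(v^2)\big)\Big)=\exp\Big(-4\pi^2\alpha_0\,\mathsf M_\beta\Big(\frac v{2\pi i},x\Big)\Big).$$
For $\beta\ne0$, the resulting connected series depends on $b$ through $e^{b\cdot\beta}$. The first leg therefore contributes $\varpi\,b_0\cdot\beta$. Substituting $v+b=2\pi i\,h_0u/\varpi$ and replacing $\lambda$ by $\lambda/\varpi$ gives (5.1). ∎

*Proof of Theorem 3.2.*

*Step 1: regularity.* Take $\beta=s_\mu$ and the coefficient of $\lambda^{-2}$ in (5.1). This is an identity $\mathcal A=e^{\mathcal Q}\mathcal B$, with $\mathcal Q=\alpha\,\mathsf m_\beta+\beta\cdot\varphi$. By (3.3), both $\mathcal A$ and $\mathcal B$ are nonzero power series in $u$ with regular coefficients. For each partial derivative in $u$ we have
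$$\mathcal A\mathcal B\,\partial\mathcal Q=\mathcal B\,\partial\mathcal A-\mathcal A\,\partial\mathcal B .$$
So the coefficients of the polynomial $\partial\mathcal Q$ are quotients of regular series.

Fix a point of the universal cover of $\mathcal U\setminus\{0\}$. For a series in $u$, let $\mathrm{ord}$ be the least order of vanishing of its coefficients there. This is additive on products, by Gauss's lemma. The right side has order at least $\mathrm{ord}\,\mathcal A+\mathrm{ord}\,\mathcal B$, so $\partial\mathcal Q$ has no pole.

Since sections span $H_2(S)$, both $\alpha$ and $\varphi$ are regular for every frame. By (5.1), the Taylor coefficients of every $\mathsf Z_\beta$ at $u_0$ are regular.

*Step 2: monodromy.* Let $\mathrm{Im}\,\tau$ be large, let $A\in\Gamma'$, and choose a path in $\mathfrak H'$ from $\tau$ to $A\tau$. Its image is a loop in $\mathcal U\setminus\{0\}$. This loop carries the initial frame to a frame $W'$, and $\varpi$ to $\mathsf j\varpi$. Continue (5.1) along the loop and compare with (5.1) for $W'$. The continuation $\mathsf Z^\#_\beta$ satisfies
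$$\mathsf Z^\#_\beta\big(A\tau,\ u_0(A\tau)+u/\mathsf j,\ \lambda/\mathsf j\big)=\kappa_1^\beta\exp\big(\alpha_1\mathsf M_\beta+\beta\cdot\varphi_1(u)\big)\,\mathsf Z_\beta(\tau,u_0\pm u,\lambda),\tag{5.2}$$
where the sign and the functions $\kappa_1,\alpha_1,\varphi_1$ of $\tau$ do not depend on $\beta$.

Now $\mathsf j\,u_0(A\tau)=((a\tau+b)/3,0)$ is congruent to $u_0$ modulo $\tau\Lambda+\Lambda$. Also $d$ and $\mathsf m_\beta$ are linear in $\beta$. So by (3.2), the law asserted in the theorem is an identity of the shape (5.2), with sign $+$ and explicit $\kappa_2,\alpha_2,\varphi_2$.

The leading coefficients (3.3) satisfy both identities. If the sign in (5.2) were $-$, the divisor of $\theta_{E_8}(\tau,\cdot)$ would be invariant under translation by $2\tau\mu/3$ for every $\mu$. This is impossible, because that divisor is a principal polarization. So the sign is $+$, and the two prefactors agree on all sections. Sections generate $H_2(S,\mathbb Z)$, so $(\kappa_1,\alpha_1,\varphi_1)=(\kappa_2,\alpha_2,\varphi_2)$.

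Thus (5.2) is the asserted law, for every $\beta$. The case $A=1$ shows that the Taylor coefficients of $\mathsf Z_\beta$ at $u_0$ are single-valued on $\mathfrak H'$.

*Step 3: holomorphy.* The exponents of $q$ in $\mathsf Z_\beta$ are nonnegative. By (3.2), its exponents in $u$ therefore vanish on the radical of the semidefinite form $\mathsf m_\beta$. So each coefficient of $\mathsf Z_\beta$ in $\lambda$ is a finite sum $\sum_rh_r(q)\,\theta_r(\tau,u)$. Here the $h_r$ are formal Laurent series, and the $\theta_r$ are theta functions of index $\mathsf m_\beta$, normalized to have integral exponents.

The $\theta_r$ are linearly independent for each $\tau$. Their Taylor coefficients at $u_0$ thus form a matrix of full rank at every point. Solving this linear system shows that each $h_r$ converges near $q=0$ and continues holomorphically to $\mathfrak H'$. It has period one, so by (4.4) it is holomorphic on $\mathfrak H$.

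The transformation law now holds for $\Gamma'$, which contains $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. It is trivial for $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. These two matrices generate $SL_2(\mathbb Z)$. ∎

## 6 The Partition Functions as Siegel–Jacobi Forms

We now return to the abelian surface fibration and fix $d\ge1$. Call a series $\sum_{m\ge0}h_m(\tau,z,\lambda)Q^m$ *covariant of weight $k$* if each $h_m$ has weight $k$ and index $m(z^2+dx^2)$. For a family indexed by $\nu$, we include the Weil representation in this law. Weights of covariant series add under products.

Let $F_g^+$ be the part of $F_g$ with positive powers of $Q$, and put
$$Z^+=\exp\sum_g\lambda^{2g-2}F_g^+,\qquad\mathcal E_d=\prod_{n\ge1}(1-q^n)^{12d}\,\exp\Big(-\frac{d(d+1)}{24}E_2\lambda^2\Big)\,Z^+ .$$

**Proposition 6.1.** *The family $(\mathcal E_dZ_{d,\nu})_\nu$ is covariant of weight $6d-4$. The coefficients of $Z_{d,\nu}$ in $Q$ and $\lambda$ are holomorphic on $\mathfrak H\times\mathbb C$.*

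*Proof.* By definition,
$$Z^+Z_d=\sum_{\beta\cdot f=d}\mathsf Z_\beta\,Q^m\,\mathbf e((\mu_2,w_2)).$$
Put $m'=m-(\mu_2,\mu_2)/2d$ and $w=w_1+z\mu_2/d$. Then $\mathsf Z_\beta$ is a combination of the genus one theta series of index $dE_8$ in the variable $w$. Its coefficients are those of $Q^{m'}$ in the series $Z^+Z_{d,(\nu_1,\mu_2)}$. Since $K_S=-f$, we have
$$\mathsf M_\beta=\tfrac d2(w,w)+m'(z^2+dx^2)-\tfrac{d(d+1)}2\,x^2 .$$
The theta series are linearly independent, of weight $4$ and index $\frac d2(w,w)$. The factor involving $E_2$ cancels the last term of the index. Both claims now follow from Theorem 3.2. ∎

The series $\mathcal E_d$ is not symmetric in $q$ and $Q$. The purpose of $\Psi_d$ is to remove it.

**Proposition 6.2.** *The series $\mathcal E_d\Psi_d$ is covariant of weight $0$.*

*Proof.* The terms of $\log(\mathcal E_d\Psi_d)$ with positive powers of $Q$ add up to
$$\sum_g\lambda^{2g-2}\,\mathcal K^d_{2g-2}F_g^++\tfrac{6d}5\,\mathcal K^d_0F_1^+ .$$
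This is covariant of weight $0$, by (1.1) and Lemma 2.2.

For the coefficient of $Q^0$, put
$$\mathcal L=\mathrm{Li}_1(y)+\sum_{n\ge1}\big(\mathrm{Li}_1(q^ny)+\mathrm{Li}_1(q^ny^{-1})\big),\qquad\text{so that}\qquad(y\partial_y)^2\mathcal L=\wp-\frac{E_2}{12}.$$
At $Q=0$, formula (1.1) gives
$$F_1=\mathcal L+10\sum_{n\ge1}\mathrm{Li}_1(q^n),\qquad\square^rF_g=12c_{2g-2}(-1)\,\big(-\tfrac14\big)^r(y\partial_y)^{2g-2+2r}\mathcal L\quad(r\ge1),$$
with $12c_{-2}(-1)=12$ and $12c_0(-1)=1$. The coefficient of $\lambda^0$ in $\log\Psi_d|_{Q=0}$ is therefore
$$-\tfrac{6d}5\mathcal L+\tfrac{6d}5\Big(\mathcal L+10\sum_n\mathrm{Li}_1(q^n)\Big)=-12d\sum_n\log(1-q^n).$$
The coefficient of $\lambda^2$ is
$$\Big(\frac{d^2}{10}-\frac d2-\frac{3d^2}5\Big)(y\partial_y)^2\mathcal L=-\frac{d(d+1)}2\Big(\wp-\frac{E_2}{12}\Big).$$
For $k\ge2$, the coefficient of $\lambda^{2k}$ is a constant multiple of $(y\partial_y)^{2k-2}\wp$.

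Adding $\log\mathcal E_d|_{Q=0}$ cancels the logarithms and the $E_2$ term. What remains is a combination of the $\lambda^{2k}(y\partial_y)^{2k-2}\wp$ with $k\ge1$. Each of these has weight $0$ and index $0$. ∎

*Proof of Theorem 1.1.* By the two propositions, the family $Z_{d,\nu}/\Psi_d$ is covariant of weight $6d-4$. It is $\lambda^{-2d}$ times a power series in $\lambda^2$. So there are unique series $G_{k,\nu}$, independent of $\lambda$, with
$$Z_{d,\nu}/\Psi_d=\sum_{k\ge0}\lambda^{2k-2d}\,\mathcal K^d_{4d-4+2k}\,G_{k,\nu}.\tag{6.1}$$
We check the hypotheses of Theorem 2.1 for the family $\chi_{10}^kG_k$.

*The modular law.* If a covariant series of weight $6d-4$ begins with $\lambda^{2k-2d}$, its first coefficient obeys the Jacobi modular law of weight $4d-4+2k$. By Lemma 2.2, the corresponding term of (6.1) is again covariant of weight $6d-4$, and we may subtract it. By induction, the coefficient of $Q^m$ in $G_k$ has weight $4d-4+2k$ and index $mz^2$.

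*Holomorphy.* By the proof of Proposition 6.2, the coefficient of $\lambda^{2k}Q^m$ in $\Psi_d^{-1}$ has poles only at $z\in\mathbb Z+\mathbb Z\tau$, of order at most $2k$. The operator $\square$ raises the order of a pole by at most two. So the same bound holds for $G_k$. Every Fourier–Jacobi coefficient of $\chi_{10}$ vanishes to order at least two at these points. Hence the coefficients of $\chi_{10}^kG_k$ are holomorphic.

*Symmetry.* The group $GL_2(\mathbb Z)$ is generated by two substitutions.

The first is $(z,\sigma)\mapsto(z+\tau,\ \sigma+2z+\tau)$, which acts on each coefficient in $Q$ as a meromorphic function. It fixes $\Psi_d$, because the coefficient of $Q^0$ in $\log\Psi_d$ is elliptic in $z$ and the others are heat derivatives of Jacobi forms.

The second is $q\leftrightarrow Q$, acting on the ring
$$\mathbb Q[y^{\pm1/d},(1-y)^{-1}][[q^{1/d},Q^{1/d}]].$$
This ring contains the $\lambda$-coefficients of all the series in (6.1), since $\mathrm{Li}_1(y)$ cancels in $\log\Psi$. The substitution fixes $\Psi_d$ by (1.1).

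Both substitutions commute with $\square$ and fix $\chi_{10}$. By Proposition 3.1 they permute the $Z_{d,\nu}$ as $\rho_d$ prescribes. They therefore permute the $\chi_{10}^kG_{k,\nu}$ in the same way.

*The cusp.* The series
$$\mathcal S_{d,k}=\sum_\nu\chi_{10}^kG_{k,\nu}\,\Theta_{d,\nu}$$
has integral exponents. Its components contain no negative powers of $q$ or $Q$. By the symmetry, they are supported on positive semidefinite matrices.

Thus $\chi_{10}^kG_k$ is a symmetric formal series of holomorphic Jacobi forms of weight $4d-4+12k$ and type $\rho_d$. By Theorem 2.1 it is a Siegel modular form. So $\mathcal S_{d,k}$ is a holomorphic Siegel–Jacobi form of weight $4d+12k$, and (6.1) is the asserted formula. ∎

*Proof of Corollary 1.2.* Meromorphy follows from the theorem. The off-diagonal entries of the matrix in (a) have product $z^2+dx^2$. So covariance is exactly the stated law for the subgroup $SL_2(\mathbb Z)$. The law for integer translations and for $GL_2(\mathbb Z)$ was shown above; note that $U$ sends $x$ to $(\det U)x$ and our series are even in $x$. These subgroups generate $Sp_4(\mathbb Z)$.

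For (b), take the logarithm of $\sum Z_d\mathsf v^d$ and use the theorem. Each $F_{g,d}$ involves finitely many of the $\mathcal S_{d',k}$, and each of these lies in a finite dimensional space. The coefficients in (1.1) grow at most like $e^{O(m+n)}$. So the $\square^rF_h$ and the product expansion of $\chi_{10}$ converge in the stated region, and hence so does $F_{g,d}$. ∎

**Example 6.3.** For $d=1$ the representation $\rho_1$ is trivial, so $\mathcal S_{1,0}$ is a constant multiple of $\Theta_{1,0}$. The constant is $1$ by (3.3). Thus $F_{0,1}=\Psi\,\Theta_{1,0}$. Using
$$\big(4q\partial_q-(y\partial_y)^2\big)\phi_{-2}=-2\phi_0-\tfrac56E_2\phi_{-2},$$
we find
$$\Psi=\prod_{(m,n,l)>0}\big(1-Q^mq^ny^l\big)^{-c(4nm-l^2)},\qquad\sum_{n,l}c(4n-l^2)q^ny^l=12\phi_0-E_2\phi_{-2}.$$
This recovers [P2, Theorem A], up to the normalizing factor $(qQ)^{-1/2}$ used there. That result was proved through open Gromov–Witten theory, so it is an independent check on the constants in $\Psi_d$.

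**Remark 6.4.** The coefficient of $Q^m$ in $\Psi/(\Psi|_{Q=0})$ has degree exactly $m$ in $E_2$, with top term $(-E_2\phi_{-2})^m/m!$. So already the Fourier–Jacobi coefficients of $F_{0,1}$ have unbounded depth. This is why a correcting factor such as $\Psi_d$ appears in positive base degree.
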